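\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\W}{\mathcal{W}_1}
\newcommand{\F}{\mathcal{F}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}

\title[Universality of $\W(\bG)$ over Carnot groups]{Universality of the Wasserstein space $\W(\bG)$ over non-abelian Carnot groups}
\author{Claude}
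\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which finite metric spaces can be approximated inside the $1$-Wasserstein space $\W(\bG)$ over a non-abelian Carnot group: all of them. The main result says that for every homogeneous norm on $\bG$, every finite metric space without degenerate triangles embeds isometrically into $\W(\bG)$, and the Lipschitz-free space over $\bG$ has no finite cotype. This holds already for the three-dimensional Heisenberg group, and it settles Bourgain's universality problem for these groups. We also prove that $\HH^n$ has no bi-Lipschitz embedding into $\W(\bG)$ if the first layer of $\bG$ has dimension less than $2n$, which extends the theorem of Cheeger and Kleiner. Thus the spaces $\W(\HH^n)$ have the same finite subsets up to arbitrarily small distortion, yet no two of them are bi-Lipschitz equivalent.
\end{abstract}

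\maketitle
\tableofcontents

\section{Introduction: motivation and main results}

A basic way to understand a metric space is to find out which finite configurations it contains. The space is called \emph{universal} if every finite metric space embeds into it with uniformly bounded distortion. Bourgain \cite{Bou} proved that the $1$-Wasserstein space over $\ell_1$ is universal, and he asked whether this can happen over the plane. In linear terms, $\W(X)$ is universal precisely when the Lipschitz-free space $\F(X)$ has no finite cotype. Andoni, Naor and Neiman \cite{ANN} discuss the problem for all finite-dimensional Euclidean spaces. They show that for $p>1$ the space $\mathcal W_p(\R^3)$ contains the $1/p$-snowflake of every finite metric space almost isometrically, but their embeddings degenerate as $p\to1$. For $p=1$, the related question of embeddability into $L^1$ is treated in \cite{NS,GORY}.

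A second line of research studies how much of $X$ is remembered by its Wasserstein spaces, mostly through their isometries; see \cite{K,GTV,Le}. Balogh, Titkos and Virosztek \cite{BTV} proved that if $\bG$ is a Carnot group with a horizontally strictly convex norm, then every isometry of $\W(\bG)$ is induced by an isometry of $\bG$. Linear isometries of $\F(\bG)$ are studied in \cite{CDT}. It is natural to ask where this information about $\bG$ is stored. Is it visible in finite configurations of measures, and does any of it survive a bi-Lipschitz change of the distance? Our main result shows that finite configurations carry essentially none of it.

\begin{theorem}\label{main}
Let $\bG$ be a non-abelian Carnot group with an arbitrary homogeneous norm, and let $\eps>0$.
\begin{itemize}
\item[(i)] Every finite metric space embeds into $\W(\bG)$ with distortion at most $1+\eps$.
\item[(ii)] Every finite metric space in which the triangle inequality is strict for all triples of distinct points embeds isometrically into $\W(\bG)$.
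\item[(iii)] Every finite-dimensional normed space is $(1+\eps)$-isomorphic to a subspace of $\F(\bG)$ which is the range of a projection of norm at most $C(\bG)$.
\end{itemize}
\end{theorem}

In particular, $\F(\bG)$ has no finite cotype, although it contains no copy of $c_0$ by \cite{APQ}. The essential case is the first Heisenberg group $\HH^1$. This group contains no horizontal plane and has a one-dimensional center, and all other cases follow from it.

The second result shows that $\bG$ does remain visible in infinite subsets of $\W(\bG)$, even in the bi-Lipschitz category.

\begin{theorem}\label{collapse}
Let $\bG$ be a Carnot group whose first layer has dimension $k<2n$. Then no non-empty open subset of $\HH^n$ admits a bi-Lipschitz embedding into $\F(\bG)$, and hence none admits one into $\W(\bG)$.
\end{theorem}

Since $\F(\R)=L^1(\R)$, the case $\bG=\R$ is the non-embedding theorem of Cheeger and Kleiner \cite{CK}. Together, the two theorems give the following.

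\begin{corollary}\label{cor}
For all $n,m\geq1$, every finite subset of $\W(\HH^n)$ embeds into $\W(\HH^m)$ with distortion arbitrarily close to $1$. The whole space $\W(\HH^n)$ has a bi-Lipschitz embedding into $\W(\HH^m)$ if and only if $n\leq m$.
\end{corollary}

To prove Theorem \ref{main}, we construct a subset of $\HH^1$ and a Lipschitz map $f$ from it into a given normed space, so that any other Lipschitz map is somewhere close to a linear function of $f$. The passage from affine approximation to complemented subspaces is in the spirit of \cite{BJLPS}. We find the linear behaviour by maximizing a difference quotient, an idea due to Fitzpatrick \cite{Fi} and Preiss \cite{Pr}. We also use coarse differentiation on a recursively built graph, as in \cite{EFW,LR}. The group structure enters through one observation: a horizontal line can be displaced vertically by $Q$ within time $T$ at a bending energy of order $Q^2/T^3$, whereas a Euclidean line needs $Q^2/T$.

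In Section 2 we collect notation and standard facts. Section 3 contains the proof of Theorem \ref{main}, and Section 4 that of Theorem \ref{collapse} and Corollary \ref{cor}.

\section{Preliminaries on Wasserstein spaces and Carnot groups}

For a complete separable metric space $(X,d)$, let $\W(X)$ be the set of Borel probability measures with finite first moment. By the Kantorovich--Rubinstein duality, its distance is
\[
d_1(\mu,\nu)=\|\mu-\nu\|,\qquad \|\xi\|:=\sup\{\langle\xi,\psi\rangle:\Lip\psi\leq1\},
\]
where $\langle\xi,\psi\rangle=\int\psi\dd\xi$. Let $\F_0(X)$ be the space of finitely supported signed measures of total mass zero with this norm. Its completion is the Lipschitz-free space $\F(X)$, and $\mu\mapsto\mu-\delta_{x_0}$ embeds $\W(X)$ isometrically into $\F(X)$. A \emph{molecule} is an element $(\delta_x-\delta_{x'})/d(x,x')$.

We use the following facts from \cite{W}. The unit ball of $\F_0(X)$ is the convex hull of the molecules. The dual of $\F_0(X)$ is the space of Lipschitz functions modulo constants. The inclusion $\F(A)\subseteq\F(X)$ is isometric for $A\subseteq X$. A Lipschitz map $f$ from $X$ into a Banach space induces the operator $\widehat f\xi=\langle\xi,f\rangle$ of norm $\Lip f$.

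A Carnot group $\bG$ is a simply connected Lie group with a stratified Lie algebra $V_1\oplus\dots\oplus V_s$. We write $D_\lambda$ for its dilations. A \emph{homogeneous norm} is a symmetric subadditive function $N:\bG\to[0,\infty)$ which vanishes only at the identity $e$ and satisfies $N\circ D_\lambda=\lambda N$. It defines the left-invariant distance $d(g,g')=N(g^{-1}g')$. Homogeneous norms are continuous and mutually equivalent, and their distances are doubling. The Heisenberg group $\HH^n$ has $V_1=\R^{2n}$ and $V_2=\R Z$, with the bracket given by the standard symplectic form.

Two further results will be needed. By Lee and Naor \cite{LN}, a Lipschitz map from a subset of a doubling space into a Banach space extends to the whole space, and the Lipschitz constant grows by a factor depending only on the doubling constant. By Pansu \cite{P89}, a real Lipschitz function $F$ on an open subset of $\HH^n$ is differentiable almost everywhere. At such a point $g$, the horizontal derivative $X_vF(g)$ is linear in $v\in V_1$, and $F(g\exp(r^2Z))-F(g)=o(r)$.

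\begin{lemma}\label{coord}
Let $N$ be a homogeneous norm on $\HH^1$. There are coordinates $(t,y,z)$ and a constant $C_0\geq1$ such that
\[
(t,y,z)^{-1}(t',y',z')=\big(t'-t,\;y'-y,\;z'-z-y(t'-t)\big),
\]
and
\begin{equation}\label{norm}
N(0,y,0)=|y|\leq N(t,y,z),\qquad C_0^{-1}N(t,y,z)\leq|t|+|y|+|z|^{1/2}\leq C_0N(t,y,z).
\end{equation}
\end{lemma}

\begin{proof}
Let $g=\exp(v+cZ)$ with $v\in V_1$. Then $N(\exp(v+cZ/j))=N(g^j)/j\leq N(g)$ for all $j\in\mathbb N$, so $N(\exp v)\leq N(g)$. It follows that $v\mapsto N(\exp v)$ is a norm on $V_1$. Take a unit vector $Y$, a norming functional of $Y$, and a non-zero vector $X$ in the kernel of this functional. Assign the coordinates $(t,y,z)$ to $\exp(z[Y,X])\exp(tX)\exp(yY)$. This gives the group law and the first part of \eqref{norm}. The second part follows from homogeneity and continuity.
\end{proof}

\section{Universality of $\W(\bG)$: Proof of Theorem \ref{main}}

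Fix a non-zero finite-dimensional normed space $(E,\|\cdot\|)$ and a Euclidean norm $|\cdot|\geq\|\cdot\|$ on it. We also write $|\cdot|$ for the Euclidean norms of $\R\oplus E$ and $\R^m$. We begin with a combinatorial model, which will later be realized inside $\HH^1$.

A \emph{pin} is a point $p=(y,v)\in\R\oplus E$, and $y$ is its \emph{height}. A \emph{chain} is a non-empty finite set of pins in which any two satisfy $\|v-v'\|\leq|y-y'|$. A \emph{play} is a finite sequence of chains $\nu=(S_0,\dots,S_n)$ with
\[
S_0=\{0\},\qquad S_i\cap S_{i+1}\neq\emptyset,\qquad \#(S_{i+1}\setminus S_i)\leq1.
\]
Thus in one move we may discard pins and add at most one new pin. We put $S_\nu=S_n$. The plays form a rooted tree $\cT$, in which the children of $\nu$ are its extensions by one move. Subtrees always contain the root.

\begin{definition}
Let $\eta\geq0$. An \emph{$\eta$-labeling} of a subtree is a family of maps $h_\nu:S_\nu\to\R^m$ such that
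\begin{align*}
|h_\nu(p)-h_\nu(p')|&\leq|y-y'|&&\text{for }p,p'\in S_\nu,\\
|h_\nu(p)-h_{\nu'}(p)|&\leq\eta&&\text{if $\nu'$ is a child of $\nu$ and }p\in S_\nu\cap S_{\nu'}.
\end{align*}
A pair $(a,b)\in E\times\R^m$ \emph{occurs} in $h$ if for some $\nu$ and some $p,p'\in S_\nu$ with $y<y'$,
\[
a=\frac{v'-v}{y'-y},\qquad b=\frac{h_\nu(p')-h_\nu(p)}{y'-y}.
\]
\end{definition}

The next lemma says that every labeling is somewhere almost linear.

\begin{lemma}\label{game}
Let $B$ be a finite subset of the unit ball of $E$, let $m\in\mathbb N$ and $\delta>0$. There are a finite subtree $\cT_0$ and $\eta>0$ with the following property. For every $\eta$-labeling $h$ of $\cT_0$ there is an affine map $\alpha:E\to\R^m$ such that, for each $a\in B$, some pair $(a,b)$ with $|b-\alpha(a)|<\delta$ occurs in $h$.
\end{lemma}

\begin{proof}
First let $h$ be a $0$-labeling of the whole tree $\cT$. For $\|a\|\leq1$, let $\Sigma_a(h)$ be the closure of the set of those $b$ for which $(a,b)$ occurs. This set is non-empty, as $\{0,(1,a)\}$ is a chain.

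We claim that for each coordinate $i\leq m$ there are a $0$-labeling $h'$ of $\cT$ and an affine function $\alpha_i$ such that, for all $a$,
\begin{equation}\label{claim}
\Sigma_a(h')\subseteq\Sigma_a(h)\cap\{b:b_i=\alpha_i(a)\}.
\end{equation}

Let $M$ be the supremum of $b_i-16|a|^2$ over all pairs occurring in $h$. Then $|M|\leq1$. Write $g$ for the $i$-th coordinate of $h$ and put $\Phi(y,v)=My+16|v|^2/y$ for $y>0$. The function $\Phi$ is smooth and positively homogeneous, and
\begin{equation}\label{Phi}
g_\nu(p')-g_\nu(p)\leq\Phi(p'-p)\qquad(p,p'\in S_\nu,\ y<y').
\end{equation}
For $r=1/j$, $j\in\mathbb N$, choose a play $\nu_j$ and pins $p^\pm=q\pm\ell(1,a_j)\in S_{\nu_j}$, with $\ell>0$, such that
\begin{equation}\label{tight}
g_{\nu_j}(p^+)-g_{\nu_j}(p^-)\geq2\ell\big(\Phi(1,a_j)-r^2\big).
\end{equation}
Here $q$, $\ell$ and $p^\pm$ depend on $j$. Since $16|a_j|^2\leq3$, we have $\|a_j\|\leq1/2$.

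Fix a play $\nu=(S_0,\dots,S_n)$. For large $j$, the sets
\[
\{p^-,p^+\}\cup(q+\ell rS_l),\qquad l=0,\dots,n,
\]
are chains, and appending them to $\nu_j$ gives a play $\nu^j$. The labels of $p^\pm$ do not change during these moves. Let $c_j$ be the label of $q$ in the first appended chain, and define
\[
h^j_\nu(p)=\frac{h_{\nu^j}(q+\ell rp)-c_j}{\ell r},\qquad p\in S_\nu.
\]
On any fixed finite subtree, $h^j$ is a $0$-labeling for large $j$, and it vanishes at the root. Hence its values are bounded in $j$. Their limits along a free ultrafilter form a $0$-labeling $h'$ of $\cT$. Every pair occurring in $h^j$ occurs in $h$, so $\Sigma_a(h')\subseteq\Sigma_a(h)$.

Put $e_j=(1,a_j)$ and $x=q+\ell rp$. Apply \eqref{Phi} to the pairs $p^-,x$ and $x,p^+$, and use \eqref{tight}. This gives
\[
2\Phi(e_j)-2r^2-\Phi(e_j-rp)\leq\frac{g_{\nu^j}(x)-g_{\nu^j}(p^-)}{\ell}\leq\Phi(e_j+rp).
\]
Both bounds equal $\Phi(e_j)+r\,D\Phi(e_j)p+O(r^2)$. Subtracting the same estimate for the root, we see that the $i$-th coordinate of $h^j_\nu(p)$ is $D\Phi(e_j)p+O(r)$. So the $i$-th coordinate of $h'_\nu(p)$ equals $\Lambda(p)$, where $\Lambda=\lim D\Phi(e_j)$ is a linear functional independent of $\nu$. This proves \eqref{claim} with $\alpha_i(a)=\Lambda(1,a)$.

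Applying the claim successively for $i=1,\dots,m$, we obtain an affine map $\alpha$ such that
\begin{equation}\label{exact}
\alpha(a)\in\Sigma_a(h)\qquad\text{whenever }\|a\|\leq1.
\end{equation}

Now suppose that the lemma fails. For each pair $(\cT_0,\eta)$ with $\eta\leq1$ choose a counterexample, normalized to vanish at the root. The label of a given pin of a given play is then bounded, so a subnet converges pointwise to a $0$-labeling of $\cT$. By \eqref{exact}, finitely many pairs of pins witness the conclusion of the lemma for this limit. The same pairs eventually witness it along the subnet, which is a contradiction.
\end{proof}

We now pass to $\HH^1$, with the coordinates of Lemma \ref{coord}. Fix $0<\eps<1/(4C_0^3)$.

\begin{definition}
A \emph{wire} is a pair $w=(u,\varphi)$, where $u\in C^1(\R)$, $\varphi:\R\to E$, and $P_w=(\dot u,\varphi)$ is continuous and piecewise affine with finitely many pieces. Its \emph{slope} is $\dot P_w$. Its \emph{energy} and its \emph{trace} are
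\[
\En(w)=\int_\R|\dot P_w|^2\dd t,\qquad j_w(t)=(t,\dot u(t),u(t))\in\HH^1.
\]
For two wires $w,\tilde w$ put
\[
\sigma_{w,\tilde w}=\max\big\{|\dot u-\dot{\tilde u}|,\ \eps|u-\tilde u|^{1/2}\big\}.
\]
A family of wires is \emph{$\Lambda$-compatible} if $\|\varphi(t)-\tilde\varphi(t)\|\leq\Lambda\sigma_{w,\tilde w}(t)$ for any two members and all $t$.
\end{definition}

\begin{lemma}\label{lip}
Let $\cU$ be a $(1+\eps)$-compatible family of wires with slopes at most $2\eps$. Then each trace $j_w$ is $3C_0$-Lipschitz. The formula $f(j_w(t))=\varphi(t)$ defines a map on the union of the traces, with $\Lip f\leq1+6C_0\eps$.
\end{lemma}

\begin{proof}
The first assertion follows from \eqref{norm} and Taylor's formula, since $|\ddot u|\leq1$. Let $D=d(j_w(t),j_{\tilde w}(t'))$. By \eqref{norm} we have $|t-t'|\leq C_0D$, and so $d(j_w(t),j_{\tilde w}(t))\leq4C_0^2D$. Using \eqref{norm} again,
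\[
\eps|u(t)-\tilde u(t)|^{1/2}\leq4\eps C_0^3D\leq D,\qquad|\dot u(t)-\dot{\tilde u}(t)|\leq D+2\eps C_0D.
\]
Therefore
\[
\|\varphi(t)-\tilde\varphi(t')\|\leq(1+\eps)(1+2\eps C_0)D+2\eps C_0D\leq(1+6C_0\eps)D.\qedhere
\]
\end{proof}

A pin $p=(y,v)$ determines the straight wire $L_p(t)=(yt,v)$. A \emph{device} over a chain $S$ is a finite $1$-compatible family of wires with slopes at most $\eps$, which satisfies two further conditions. It contains $L_p$ for all $p\in S$, and each of its members agrees outside a bounded interval with some $L_p$, $p\in S$. We call this $p$ the \emph{base} of the member. Two wires $k,\tilde k$ are \emph{$\theta$-linked} if for some $s\in\R$,
\[
j_k(s)=j_{\tilde k}(s)\qquad\text{and}\qquad|s|\max\{\En(k),\En(\tilde k)\}<\theta.
\]

\begin{lemma}\label{device}
Let $\cT_0$ be a finite subtree and $\theta>0$. There are a device $\cK$ over $\{0\}$, wires $k_{\nu,p}\in\cK$ and numbers $\zeta_\nu$, where $\nu\in\cT_0$ and $p\in S_\nu$, such that:
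\begin{itemize}
\item[(a)] $k_{\nu,p}=(u,\varphi)$ satisfies $(\dot u(0),\varphi(0))=p$ and $u(0)=\zeta_\nu$;
\item[(b)] $k_{\nu,p}$ and $k_{\nu',p}$ are $\theta$-linked if $\nu'$ is a child of $\nu$ and $p\in S_\nu\cap S_{\nu'}$.
\end{itemize}
\end{lemma}

\begin{proof}
We describe two operations on devices. In both, all given wires agree with their base lines for $|t|\geq R$, and $T>R$ is a large parameter. We write $\gamma>0$ for a lower bound on the differences of heights of distinct pins in the chain at hand.

\smallskip\noindent\emph{Removing a pin from the base.} Suppose we have a device over a chain $S\cup\{p\}$, where $p=(y,v)\notin S\neq\emptyset$. Let $\hat p=(\hat y,\hat v)\in S$ have the height nearest to $y$. Fix an odd, piecewise quadratic $C^1$ function $\psi$ with $\psi=0$ on $[0,2]$, $\psi(t)=t$ for $t\geq4$, and $0\leq\psi(t)\leq t$ for $t\geq0$. Let $\omega(t)=\min\{1,(|t|-1)_+\}$. To each wire with base $p$, add
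\[
\big((\hat y-y)T\psi(t/T),\ (\hat v-v)\omega(t/T)\big).
\]
These wires now have base $\hat p$.

Nothing changes for $|t|\leq T$. For $|t|\geq T$ all modified wires coincide, and their ratio $u(t)/t$ lies between $y$ and $\hat y$. Hence their first component differs by at least $\gamma T$ from that of $L_q$, for $q\in S\setminus\{\hat p\}$. The same holds for $q=\hat p$ when $T\leq|t|\leq2T$, while for $|t|\geq2T$ their second component equals $\hat v$. The second components are bounded independently of $T$, so the family is $1$-compatible for large $T$. The added slope and energy are $O(1/T)$, and the added slope is supported where the old slope vanishes. Thus we obtain a device over $S$.

\smallskip\noindent\emph{Merging devices.} Let $\cK_1,\dots,\cK_r$ be devices over subchains of $S$, and let $\cK_0=\{L_p:p\in S\}$. Fix a piecewise quadratic $C^1$ function $0\leq\chi\leq1$ which is $1$ on $[-1,1]$ and $0$ outside $[-2,2]$. Add $(iQ\chi(t/T),0)$ to all wires of $\cK_i$, and take the union over $i=0,\dots,r$. We choose first $Q$ and then $T$ large.

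Wires with the same index $i$ remain compatible. For wires with different indices there are three ranges to check.
\begin{itemize}
\item For $|t|\leq R$, their first components differ by at least $Q-O(1)$.
\item For $R\leq|t|\leq T$, the values $P_w(t)$ are their base pins, which belong to the chain $S$.
\item For $|t|\geq T$, wires with the same base have the same second component. Wires with different bases have first components differing by at least $\gamma T-rQ$.
\end{itemize}
Hence the union is $1$-compatible. The added slope is $O(Q/T^2)$ and is supported where the old slope vanishes. The added energy is $O(Q^2/T^3)$. So we obtain a device over $S$. Moreover, if $L_p\in\cK_i$, then its modified copy meets $L_p\in\cK_0$ at $s=2T$. These two wires are $\theta$-linked for large $T$, because
\begin{equation}\label{cheap}
2T\cdot O(Q^2/T^3)\longrightarrow0.
\end{equation}

\smallskip
For large $T$, both operations preserve any given finite set of $\theta$-links inside one of the original devices. Indeed, the meeting points persist, and the energies increase by $o(1)$. They also preserve (a), after a change of $\zeta_\nu$.

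We can now argue by induction from the leaves of $\cT_0$ to the root. For each $\nu$ we construct a device over $S_\nu$ which satisfies (a) and (b) for $\nu$ and its descendants, with $k_{\nu,p}=L_p$. For a leaf, take $\{L_p:p\in S_\nu\}$. Otherwise, take the device of each child $\nu'$. If $S_{\nu'}$ has a pin outside $S_\nu$, remove this pin from the base; the lines $L_p$ with $p\in S_\nu\cap S_{\nu'}$ are not affected. Then merge the resulting devices over $S_\nu$. The links between $\nu$ and its children are supplied by \eqref{cheap}.
\end{proof}

Let $\cK$ be a device over $\{0\}$ whose wires vanish outside $[-R,R]$. For $k=(u,\varphi)\in\cK$ and an interval $J=[c-\lambda R,c+\lambda R]$, put
\[
k_J(t)=\Big(\lambda^2u\Big(\frac{t-c}{\lambda}\Big),\ \lambda\varphi\Big(\frac{t-c}{\lambda}\Big)\Big).
\]
This rescaling preserves slopes and $1$-compatibility. We next attach copies of $\cK$ at many scales, so that every Lipschitz map is almost affine along the low-energy wires of some copy.

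\begin{lemma}\label{sample}
For every $\delta>0$ there is a finite $(1+\eps)$-compatible family $\cU$ of wires, with slopes at most $2\eps$, having the following property. Let
\[
A=\{j_w(t):w\in\cU,\ 0\leq t\leq1\},
\]
and let $\Psi:A\to\R^m$ be such that each $\Psi\circ j_w$ is $1$-Lipschitz. Then there are $w\in\cU$, $J=[c-\lambda R,c+\lambda R]\subseteq[0,1]$ and $b\in\R^m$ such that, for every $k\in\cK$, we have $w+k_J\in\cU$ and the function
\[
H_k(s)=\lambda^{-1}\Psi\big(j_{w+k_J}(c+\lambda s)\big)-sb
\]
satisfies
\begin{equation}\label{holder}
|H_k(s)-H_k(0)|\leq\eps^{-1}\sqrt{|s|\,\En(k)}+\delta\qquad(|s|\leq R).
\end{equation}
\end{lemma}

\begin{proof}
Choose $\tau\in(0,1)$ with $6R\sqrt\tau\leq\delta$, and an integer $n_0>1/\tau$. Put $\Lambda_n=1+\eps n/n_0$. Starting from $\cU_0=\{0\}$ and $\ell_{-1}=1$, we construct increasing $\Lambda_n$-compatible families $\cU_n$ and nested partitions of $[0,1]$ into intervals of length $\ell_n$, for $0\leq n\leq n_0$.

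Suppose that $\cU_n$ is given. There is a finite set $\Theta\subset[0,1]$, containing $0$ and $1$, such that on each component of $[0,1]\setminus\Theta$ all slopes are constant and each $\sigma_{w,\tilde w}$ is either identically zero or positive. Let $O$ be a union of open intervals centred at the points of $\Theta$, of total length at most $\tau\ell_{n-1}/2$. Outside $O$, the positive values of the functions $\sigma_{w,\tilde w}$ are at least some $\sigma_0>0$.

Refine the previous partition to intervals of length $\ell_n\leq\tau\ell_{n-1}$. Call such an interval \emph{good} if it misses $O$. For small $\ell_n$, the other intervals have total length at most $\tau\ell_{n-1}$. If $n<n_0$, set
\[
\cU_{n+1}=\cU_n\cup\{w+k_J:\ w\in\cU_n,\ k\in\cK,\ J\text{ good},\ |\dot P_w|\leq\eps\text{ on }J\}.
\]
All slopes in this family are at most $2\eps$.

To check compatibility on a good interval $J$, compare $w+k_J$ with $\tilde w+\tilde k_J$, where $k$ or $\tilde k$ may be zero. If $\sigma_{w,\tilde w}=0$ on $J$, then $w=\tilde w$ on $J$, and the compatibility of $\cK$ applies. Otherwise $\sigma_{w,\tilde w}\geq\sigma_0$ on $J$, while both sides of the compatibility inequality change by $O(\ell_n)$. Thus $\cU_{n+1}$ is $\Lambda_{n+1}$-compatible if $\ell_n$ is small enough. We take $\cU=\cU_{n_0}$.

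Let $\Psi$ be given. For $w\in\cU_n$ and a good interval $J$ of level $n$, let $a(w,J)$ be the value of $\dot P_w$ on $J$, and let $b(w,J)$ be the mean derivative of $\Psi\circ j_w$ on $J$. Put
\[
M_n=\max_{w,J}\big(|b(w,J)|^2-\eps^{-2}|a(w,J)|^2\big).
\]
Then $0\leq M_n\leq1$, the lower bound coming from the zero wire. Hence $M_{n+1}\leq M_n+\tau$ for some $n<n_0$. Fix this $n$ and a maximizing pair $(w,J)$, with values $a$ and $b$. Since $M_n\geq0$, we have $|a|\leq\eps$. So $w+k_J\in\cU_{n+1}$ for all $k\in\cK$.

Fix $k\in\cK$. Let $\bar h$ be the piecewise affine interpolation of $\Psi\circ j_{w+k_J}$ at the partition points of level $n+1$. On the good intervals of that level,
\[
|\dot{\bar h}|^2\leq M_{n+1}+\eps^{-2}|a+\dot P_{k_J}|^2.
\]
The remaining intervals cover at most a fraction $\tau$ of $J$, and $|\dot{\bar h}|\leq1$ on them. The mean of $\dot{\bar h}$ on $J$ is $b$, and the mean of $\dot P_{k_J}$ is $0$. Averaging over $J$, and using $M_{n+1}\leq|b|^2-\eps^{-2}|a|^2+\tau$, we obtain
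\[
\frac1{|J|}\int_J|\dot{\bar h}-b|^2\dd t\leq\frac{\En(k)}{2R\eps^2}+2\tau.
\]
The interpolation error is at most $\ell_{n+1}\leq2R\lambda\tau$. By the Cauchy--Schwarz inequality,
\[
|H_k(s)-H_k(0)|\leq\sqrt{|s|\big(\eps^{-2}\En(k)+4R\tau\big)}+4R\tau,
\]
and \eqref{holder} follows from the choice of $\tau$.
\end{proof}

We have all the tools needed for the main theorem.

\medskip
\noindent\textbf{Proof of Theorem \ref{main}.} In the first two steps the group is $\HH^1$. Choose a finite symmetric subset $B$ of the unit ball of $E$ whose convex hull contains the ball of radius $(1+\eps)^{-1}$. Choose $\delta>0$ with $3C_0\delta\,\#B<\eps$.

\smallskip\noindent\underline{Step 1.} We construct a compact set $A\subset\HH^1$ and a map $f:A\to E$, with $\Lip f\leq L:=1+6C_0\eps$, having the following property. For every $1$-Lipschitz map $\Psi:A\to\R^B$ there are molecules $\xi_a\in\F_0(A)$ and an affine map $\alpha:E\to\R^B$ such that
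\begin{equation}\label{step1}
\langle\xi_a,f\rangle=a,\qquad|\langle\xi_a,\Psi\rangle-\alpha(a)|\leq3C_0\delta\qquad(a\in B).
\end{equation}

Take $\cT_0$ and $\eta$ from Lemma \ref{game}, with $m=\#B$. Take $\cK$ from Lemma \ref{device}, with $\theta=(\eps\eta/4)^2$. Choose $R$ so that the wires of $\cK$ vanish outside $[-R,R]$ and the times of all links in (b) lie in this interval. Let $\cU$ and $A$ be given by Lemma \ref{sample} with error $\eta/4$, and let $f$ be the map of Lemma \ref{lip}.

Given $\Psi$, apply Lemma \ref{sample} to $\Psi/(3C_0)$, and put $h_\nu(p)=H_{k_{\nu,p}}(0)$. Write $w=(u,\varphi)$ for the wire provided by that lemma. By (a), for $p=(y,v)\in S_\nu$ we have $h_\nu(p)=\Psi(x_{\nu,p})/(3C_0\lambda)$, where
\[
x_{\nu,p}=\big(c,\ \dot u(c)+\lambda y,\ u(c)+\lambda^2\zeta_\nu\big),\qquad f(x_{\nu,p})=\varphi(c)+\lambda v.
\]
By \eqref{norm}, $d(x_{\nu,p},x_{\nu,p'})=\lambda|y-y'|$. Hence $|h_\nu(p)-h_\nu(p')|\leq|y-y'|$.

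If $k$ and $\tilde k$ are linked at time $s$, then $H_k(s)=H_{\tilde k}(s)$. In this case \eqref{holder} gives
\[
|H_k(0)-H_{\tilde k}(0)|\leq2\eps^{-1}\sqrt\theta+\eta/2=\eta.
\]
So $h$ is an $\eta$-labeling of $\cT_0$. For each $a\in B$, Lemma \ref{game} provides a play $\nu$ and two pins $p,p'\in S_\nu$. The molecules of the corresponding pairs $x_{\nu,p'},x_{\nu,p}$ satisfy \eqref{step1}, after the affine map is multiplied by $3C_0$.

\smallskip\noindent\underline{Step 2.} We turn \eqref{step1} into a linear operator. Equip $\F_0(A)^B$ with the maximum norm. Let $\mathcal C$ be the non-empty convex set of tuples $(\xi_a)$ with $\|\xi_a\|\leq1$ and $\langle\xi_a,f\rangle=a$. Let $\mathcal A$ be the subspace of restrictions to $B$ of affine maps $E\to\F_0(A)$. We claim that $\Delta:=\operatorname{dist}(\mathcal C,\mathcal A)<\eps$.

Assume $\Delta>0$. By the Hahn--Banach theorem there are functions $\Psi_a$ on $A$ with $\sum_a\Lip\Psi_a=1$, such that the functional $(\xi_a)\mapsto\sum_a\langle\xi_a,\Psi_a\rangle$ vanishes on $\mathcal A$ and is at least $\Delta$ on $\mathcal C$. The map $\Psi=(\Psi_a)_{a\in B}$ is $1$-Lipschitz. Since the functional vanishes on $\mathcal A$, every vector $\langle\xi,\Psi\rangle$ with $\xi\in\F_0(A)$ belongs to
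\[
Y=\Big\{\beta\in\R^B:\ \sum_{a\in B}l(a)\beta_a=0\text{ for every affine }l:E\to\R\Big\}.
\]
Take $\xi_a$ and $\alpha$ as in \eqref{step1}. After composing $\alpha$ with the orthogonal projection onto $Y$, we may assume that it takes values in $Y$. Then $\alpha$ is a sum of terms $l(\cdot)\beta$ with $l$ affine and $\beta\in Y$, so $\sum_a\alpha(a)_a=0$. It follows that
\[
\Delta\leq\sum_{a\in B}\langle\xi_a,\Psi_a\rangle\leq3C_0\delta\,\#B<\eps,
\]
as claimed.

Choose $(\xi_a)\in\mathcal C$ and an affine map within distance $\eps$ of it. Let $T:E\to\F_0(A)$ be the linear part of this map. Then $\|Ta-\frac12(\xi_a-\xi_{-a})\|\leq\eps$ for $a\in B$, and therefore
\[
\|T\|\leq(1+\eps)^2,\qquad\|\widehat fT-I\|\leq\eps(1+\eps)L<1.
\]
Replace $T$ by $T(\widehat fT)^{-1}$. Since $\eps$ can be taken arbitrarily small, we have proved the following statement for $\HH^1$.

\begin{itemize}
\item[$(*)$] For every $\eps'>0$ there are a compact set $A$, a map $f:A\to E$ and a linear map $T:E\to\F(A)$ such that $\widehat fT=I$ and $\|T\|\Lip f\leq1+\eps'$. The values of $T$ are finite signed measures on $A$.
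\end{itemize}

\smallskip\noindent\underline{Step 3.} We prove $(*)$ for an arbitrary non-abelian $\bG$. Let $K=\exp(V_3\oplus\dots\oplus V_s)$ and let $\pi:\bG\to\bG/K$ be the quotient map. Equip $\bG/K$ with the homogeneous norm $\min_{k\in K}N(gk)$, and denote its distance by $\bar d$. Two horizontal vectors with non-zero bracket generate a graded copy of $\HH^1$ in $\bG/K$. Hence $(*)$ holds in $\bG/K$, with $T$ taking values in $\F_0(A)$ for a finite set $A$. If $K$ is trivial, we are done.

Otherwise, choose a preimage $\tilde x$ of each $x\in A$. Let $\rho$ be a probability measure on $K$ with a smooth, compactly supported density, and put $\rho_r=(D_r)_\#\rho$. Define a linear map $U_r$ by $U_r\delta_x=\rho_r*\delta_{\tilde x}$, which is the law of $k\tilde x$ when $k$ has law $\rho_r$. Clearly $\pi_\#U_r$ is the identity.

For $x,x'\in A$, choose $k\in K$ with $d(\tilde x,k\tilde x')=\bar d(x,x')$. By left invariance,
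\[
d_1(\rho_r*\delta_{\tilde x},\ \rho_r*\delta_{k\tilde x'})\leq\bar d(x,x').
\]
The exponential coordinates of $D_{1/r}k$ are $O(r^{-3})$. So the measures $\rho_r*\delta_{k\tilde x'}$ and $\rho_r*\delta_{\tilde x'}$ differ by $O(r^{-3})$ in total variation. They are supported in a ball of radius $O(r)$, so their distance tends to $0$ as $r\to\infty$. Thus the norm of $U_r:\F_0(A)\to\F(\bG)$ is at most $1+o(1)$. For large $r$, the pair $U_rT$, $f\circ\pi$ satisfies $(*)$ in $\bG$, with $2\eps'$ in place of $\eps'$.

\smallskip\noindent\underline{Step 4.} By $(*)$, the map $T$ is an isomorphic embedding of $E$ with distortion at most $1+\eps'$. Extend $f$ to $\bG$ by the theorem of Lee and Naor. Then $T\widehat f$ is a projection of $\F(\bG)$ onto $T(E)$, and its norm is at most $C(\bG)$. This proves (iii).

An $n$-point metric space is isometric to a set $\{x_1,\dots,x_n\}\subset E=\ell_\infty^n$. Choose a non-zero, compactly supported positive measure $\xi$ such that all the measures $\xi+Tx_i$ are positive. Then $\mu_i=(\xi+Tx_i)/\xi(\bG)$ are probability measures, and
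\[
d_1(\mu_i,\mu_j)=\|T(x_i-x_j)\|/\xi(\bG).
\]
This proves (i).

For (ii), let $\mathcal M\subset\R^{\binom n2}$ be the set of distance vectors of $n$-tuples of compactly supported measures in $\W(\bG)$. Dilations show that $\mathcal M$ is a cone. By the argument just given, it is dense in the cone of metrics on $n$ points.

The cone $\mathcal M$ is also convex. Let $(\mu_i)$ and $(\mu_i')$ be two tuples supported in the ball of radius $r$ around $e$. Left translate the second tuple by an element of norm at least $4r$, and denote the result again by $(\mu_i')$. Two $1$-Lipschitz functions on the two balls, each vanishing at the centre, together form a $1$-Lipschitz function on the union. By duality,
\[
d_1\Big(\frac{\mu_i+\mu_i'}2,\frac{\mu_j+\mu_j'}2\Big)=\frac{d_1(\mu_i,\mu_j)+d_1(\mu_i',\mu_j')}2.
\]
A convex subset of a finite-dimensional space contains the interior of its closure. The metrics in (ii) are interior points of the cone of metrics, so they belong to $\mathcal M$. \qed

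\medskip
We end the section by commenting on the scope of the argument.

\begin{remark}
Part (i) involves only finite subsets of $\bG$, because finitely supported measures are dense. It therefore holds for $\W(X)$ whenever every finite subset of $\bG$ embeds into $X$ with distortion arbitrarily close to $1$. By \cite{P83}, this includes the word metrics of all finitely generated nilpotent groups which are not virtually abelian. In particular it includes the discrete Heisenberg group.

The proof does not cover abelian groups, and so it does not address Bourgain's question for $\R^k$. For Euclidean lines, the left-hand side of \eqref{cheap} would be of order $Q^2$.
\end{remark}

\section{Vertical collapse of Lipschitz maps: Proof of Theorem \ref{collapse}}

We deduce Theorem \ref{collapse} from the following differentiation statement. Its proof adapts to transport flows the fact, used in \cite{FSSC,CK}, that a subset of $\HH^n$ with constant horizontal normal is invariant under the center.

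\begin{theorem}\label{diff}
Let $\bG$ be a Carnot group whose first layer has dimension $k<2n$. Let $\Omega\subseteq\HH^n$ be open and let $\mu:\Omega\to\F(\bG)$ be Lipschitz. Then for every bounded open coordinate box $B$ with $\overline B\subset\Omega$,
\[
\lim_{r\to0}\frac1r\int_B\big\|\mu(g\exp(r^2Z))-\mu(g)\big\|\dd g=0.
\]
\end{theorem}

\begin{proof}
We may use the Carnot--Carath\'eodory distances on both groups. Let $\mathcal D$ be the space of smooth functions on $\bG$ which are constant outside a compact set. For $\psi\in\mathcal D$, let $\nabla\psi:\bG\to\R^k$ be the horizontal gradient, so that $\Lip\psi=\sup|\nabla\psi|$. For a bounded continuous function $\omega\geq0$ on $\bG$, define
\[
\|\xi\|_\omega=\sup\{\langle\xi,\psi\rangle:\psi\in\mathcal D,\ |\nabla\psi|\leq\omega\}.
\]
This is a continuous seminorm on $\F(\bG)$. By separability, the supremum may be restricted to a countable family independent of $\xi$. For $\omega=1$ we recover the norm of $\F(\bG)$, by truncating Lipschitz functions and mollifying them with left translations. Put $F_\psi(g)=\langle\mu(g),\psi\rangle$.

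We first represent the horizontal derivatives of $\mu$ by a measure. Let $X_1,\dots,X_{2n}$ be an orthonormal horizontal frame of $\HH^n$. For a finite sum $\Xi(g,x)=\sum_l\eta_l(g)\nabla\psi_l(x)$, with $\eta_l\in C_c(B)$ and $\psi_l\in\mathcal D$, we have
\[
\Big|\sum_l\eta_l(g)X_iF_{\psi_l}(g)\Big|\leq\Lip\mu\cdot\sup_x|\Xi(g,x)|\qquad\text{for almost every }g.
\]
So $\Xi\mapsto\int_B\sum_l\eta_lX_iF_{\psi_l}\dd g$ is a well-defined bounded functional on a subspace of $C_0(B\times\bG;\R^k)$. By the Hahn--Banach and Riesz theorems, there are a finite positive measure $m$ on $B\times\bG$ and a Borel field of linear maps $A(g,x):\R^{2n}\to\R^k$, of norm at most $1$, such that
\begin{equation}\label{polar}
\int_B\eta\,X_vF_\psi\dd g=\int_{B\times\bG}\eta(g)\,\nabla\psi(x)\cdot A(g,x)v\dd m
\end{equation}
for all $\eta\in C_c(B)$, $\psi\in\mathcal D$ and $v\in\R^{2n}$.

Fix $v$ and $\omega$. Let $h$ be the density of the absolutely continuous part of the projection of $\omega|Av|\,m$ to $B$. By \eqref{polar}, $|X_vF_\psi|\leq h$ almost everywhere whenever $|\nabla\psi|\leq\omega$. Integrate this along the lines $g\exp(\tau v)$, take the supremum over the countable family, and use the right invariance of Haar measure. We obtain
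\begin{equation}\label{side}
\int_{U'}\big\|\mu(g\exp(sv))-\mu(g)\big\|_\omega\dd g\leq s\int_{U\times\bG}\omega|Av|\dd m,
\end{equation}
provided that $U'\exp([0,s]v)\subseteq U\subseteq B$.

Let $v$ be a unit vector. There is a unit vector $w$ with $[v,w]=Z$. For every $L\geq1$,
\[
\exp(Lrv)\exp(rw/L)\exp(-Lrv)\exp(-rw/L)=\exp(r^2Z).
\]
Write $\xi_r(g)=r^{-1}\big(\mu(g\exp(r^2Z))-\mu(g)\big)$; its norm is uniformly bounded. Let $U\subseteq B$ be open. The set of those $g\in U$ for which the above four-sided path leaves $U$ has measure tending to $0$. Applying \eqref{side} to the four sides gives
\begin{equation}\label{rect}
\limsup_{r\to0}\int_U\|\xi_r\|_\omega\dd g\leq2\int_{U\times\bG}\omega\,\big(L|Av|+L^{-1}\big)\dd m.
\end{equation}

Now we use the assumption $k<2n$. Given $\delta>0$, approximate $A$ in $L^1(m)$ by a continuous, compactly supported field. Every value of this field has a unit vector in its kernel. By uniform continuity, we can therefore find the following objects:
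\begin{itemize}
\item finitely many disjoint open boxes $U\subseteq B$, covering $B$ up to a Lebesgue null set;
\item a finite partition of unity $(\theta_j)$ on $\bG$, with $0\leq\theta_j\in\mathcal D$;
\item unit vectors $v_{U,j}$ such that
\end{itemize}
\begin{equation}\label{kernel}
\sum_{U,j}\int_{U\times\bG}\theta_j\,|Av_{U,j}|\dd m\leq\delta.
\end{equation}

Fix $\kappa>0$ and put $\omega_j=2\theta_j+\kappa$. All the gradients $\nabla\theta_j$ are supported in one compact set. By the Arzel\`a--Ascoli theorem on that set, there are finitely many $1$-Lipschitz functions $\psi_l\in\mathcal D$ with the following property. For each $1$-Lipschitz $\psi\in\mathcal D$ with $\psi(e)=0$, some $l$ satisfies $|\psi-\psi_l|\,|\nabla\theta_j|\leq\kappa$ for all $j$. Then
\[
\psi=\psi_l+\sum_j\theta_j(\psi-\psi_l),\qquad\big|\nabla\big(\theta_j(\psi-\psi_l)\big)\big|\leq\omega_j.
\]
Consequently,
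\[
\|\xi\|\leq\max_l|\langle\xi,\psi_l\rangle|+\sum_j\|\xi\|_{\omega_j}\qquad(\xi\in\F(\bG)).
\]

Apply this to $\xi=\xi_r(g)$. By Pansu's theorem and dominated convergence, the first term on the right tends to $0$ in $L^1(B)$. For the other terms use \eqref{rect} on each box $U$, with $v=v_{U,j}$ and $\omega=\omega_j$. Letting $\kappa\to0$ and using \eqref{kernel}, we arrive at
\[
\limsup_{r\to0}\int_B\|\xi_r\|\dd g\leq4L\delta+4L^{-1}m(B\times\bG).
\]
Let $\delta\to0$ and then $L\to\infty$.
\end{proof}

Since $d(g,g\exp(r^2Z))$ is a fixed positive multiple of $r$, a bi-Lipschitz map cannot satisfy the conclusion of Theorem \ref{diff}. This proves Theorem \ref{collapse}.

\begin{proof}[Proof of Corollary \ref{cor}]
The first assertion follows from Theorem \ref{main}(i). If $n\leq m$, then $\HH^n$ is a graded subgroup of $\HH^m$, and push-forward gives a bi-Lipschitz embedding of the Wasserstein spaces. If $n>m$, then Theorem \ref{collapse} shows that even the set of Dirac masses in $\W(\HH^n)$ has no bi-Lipschitz embedding into $\W(\HH^m)$.
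\end{proof}

\begin{thebibliography}{99}

\bibitem{APQ} R. J. Aliaga, E. Perneck\'a, A. Quero, \emph{Pe{\l}czy\'nski's property (V$^*$) in Lipschitz-free spaces}, arXiv:2411.15107.

\bibitem{ANN} A. Andoni, A. Naor, O. Neiman, \emph{Snowflake universality of Wasserstein spaces}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018), 657--700.

\bibitem{BTV} Z. M. Balogh, T. Titkos, D. Virosztek, \emph{Isometric rigidity of the Wasserstein space $\mathcal W_1(\mathbf G)$ over Carnot groups}, arXiv:2305.05492.

\bibitem{BJLPS} S. Bates, W. B. Johnson, J. Lindenstrauss, D. Preiss, G. Schechtman, \emph{Affine approximation of Lipschitz functions and nonlinear quotients}, Geom. Funct. Anal. 9 (1999), 1092--1127.

\bibitem{Bou} J. Bourgain, \emph{The metrical interpretation of superreflexivity in Banach spaces}, Israel J. Math. 56 (1986), 222--230.

\bibitem{CK} J. Cheeger, B. Kleiner, \emph{Differentiating maps into $L^1$, and the geometry of BV functions}, Ann. of Math. 171 (2010), 1347--1385.

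\bibitem{CDT} M. C\'uth, M. Doucha, T. Titkos, \emph{Isometries of Lipschitz-free Banach spaces}, arXiv:2402.08266.

\bibitem{EFW} A. Eskin, D. Fisher, K. Whyte, \emph{Coarse differentiation of quasi-isometries I}, Ann. of Math. 176 (2012), 221--260.

\bibitem{Fi} S. Fitzpatrick, \emph{Differentiation of real-valued functions and continuity of metric projections}, Proc. Amer. Math. Soc. 91 (1984), 544--548.

\bibitem{FSSC} B. Franchi, R. Serapioni, F. Serra Cassano, \emph{Rectifiability and perimeter in the Heisenberg group}, Math. Ann. 321 (2001), 479--531.

\bibitem{GORY} C. Gartland, M. Ostrovskii, Y. Rabani, R. Young, \emph{$L_1$-distortion of earth mover distances and transportation cost spaces on high dimensional grids}, arXiv:2602.19434.

\bibitem{GTV} Gy. P. Geh\'er, T. Titkos, D. Virosztek, \emph{Isometric study of Wasserstein spaces -- the real line}, Trans. Amer. Math. Soc. 373 (2020), 5855--5883.

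\bibitem{K} B. Kloeckner, \emph{A geometric study of Wasserstein spaces: Euclidean spaces}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 9 (2010), 297--323.

\bibitem{LN} J. R. Lee, A. Naor, \emph{Extending Lipschitz functions via random metric partitions}, Invent. Math. 160 (2005), 59--95.

\bibitem{LR} J. R. Lee, P. Raghavendra, \emph{Coarse differentiation and multi-flows in planar graphs}, Discrete Comput. Geom. 43 (2010), 346--362.

\bibitem{Le} D. Lenze, \emph{Rigidity of Wasserstein spaces over Riemannian manifolds}, arXiv:2606.21986.

\bibitem{NS} A. Naor, G. Schechtman, \emph{Planar earthmover is not in $L_1$}, SIAM J. Comput. 37 (2007), 804--826.

\bibitem{P83} P. Pansu, \emph{Croissance des boules et des g\'eod\'esiques ferm\'ees dans les nilvari\'et\'es}, Ergodic Theory Dynam. Systems 3 (1983), 415--445.

\bibitem{P89} P. Pansu, \emph{M\'etriques de Carnot-Carath\'eodory et quasiisom\'etries des espaces sym\'etriques de rang un}, Ann. of Math. 129 (1989), 1--60.

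\bibitem{Pr} D. Preiss, \emph{Differentiability of Lipschitz functions on Banach spaces}, J. Funct. Anal. 91 (1990), 312--345.

\bibitem{W} N. Weaver, \emph{Lipschitz Algebras}, 2nd ed., World Scientific, 2018.

\end{thebibliography}

\end{document}
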